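\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\C{\mathbb{C}}
\def\cM{\mathcal{M}}
\def\oM{\overline{\mathcal{M}}}
\def\cW{\mathcal{W}}
\def\cH{\mathcal{H}}
\def\cB{\mathcal{B}}
\def\sM{\mathsf{M}}
\def\sT{\mathsf{T}}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}

\title{Compact moduli of hypersurfaces with higher rational singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

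\begin{document}
\begin{abstract}
Fix $d\ge 3$ and $k\ge 0$. We prove that, once $n$ exceeds a power of $k+2$ depending only on $d$, the moduli space of smooth $n$-dimensional hypersurfaces of degree $d$ has a projective modular compactification all of whose members have $k$-rational local complete intersection singularities. The members are weighted complete intersections, regarded as orbifolds. For cubics, the GIT compactification has this property by a theorem of Park, but in every higher degree it contains reducible hypersurfaces. The new compactification is a K\"ahler quotient of a space of graded algebras.
\end{abstract}
\maketitle

\section{Introduction}

The compact moduli spaces of canonically polarized varieties and of K-semistable Fano varieties parametrize varieties with Du Bois and with rational singularities respectively. Both classes of singularities are the first terms of a hierarchy. Following Friedman and Laza \cite{FL}, a variety $X$ of dimension $n$ is \textsl{$k$-rational} if the natural maps $\Omega^p_X\to \mathbb{D}_X(\underline\Omega_X^{n-p})$ are quasi-isomorphisms for $p\le k$. A $k$-rational local complete intersection (lci) is $k$-Du Bois, and is regular in codimension $2k$. By the main theorem of \cite{FL}, the Hodge numbers $h^{p,q}$ with $p\le k$ do not change in a degeneration with such singularities.

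This raises the question of whether the higher classes are large enough to give compact moduli spaces, as they are for $k=0$. For cubic hypersurfaces, geometric invariant theory gives a positive answer:

\begin{theorem}[{Park \cite{Park}}]
A GIT semistable cubic $n$-fold, $n\ge2$, has minimal exponent at least $(n+2)/9$. In particular, it is $k$-rational if $n+2>9(k+1)$.
\end{theorem}

As Park points out, nothing of the kind holds in degree $d\ge 4$, since a product of semistable forms is semistable. We show that the answer is nevertheless positive in every degree, provided that the ambient projective space is allowed to degenerate as well.

By a \textsl{weighted complete intersection} we mean the Deligne--Mumford stack $X=[(\Spec A- 0)/\mathbb{G}_m]$, polarized by $\mathcal{O}(1)$, where $A$ is a positively graded complete intersection algebra. Let $\Def(A)$ be the base of the miniversal graded deformation of $A$, which is the germ of a vector space, and let $\Aut(A)$ be the group of graded automorphisms. Let $\cM_{n,d}$ be the coarse moduli space of smooth hypersurfaces of degree $d$ in $\mathbb{P}^{n+1}$.

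\begin{theorem}\label{main}
For every $d\ge 3$ there is a constant $c_d$ with the following property. Let $k\ge 0$ and $n\ge (k+2)^{c_d}$. Then $\cM_{n,d}$ is a dense Zariski open subset of a normal projective variety $\oM$, whose points correspond bijectively to the isomorphism classes of certain weighted complete intersections, called \textup{balanced}. The points of $\cM_{n,d}$ correspond to the smooth hypersurfaces. If $X$ is balanced, with graded algebra $A$, then:
\begin{enumerate}
\item[\rm(i)] $X$ and its affine cone $\Spec A$ have $k$-rational lci singularities.
\item[\rm(ii)] $X$ is defined in $\mathbb{P}(1^{n+2},2^{m_2},\dots,(d-1)^{m_{d-1}})$ by one equation of degree $d$ and by $m_j$ equations of degree $j$ for $2\le j<d$. The $m_j$ are bounded in terms of $d$ and $k$.
\item[\rm(iii)] $\Aut(A)$ is reductive, and there is an isomorphism of analytic germs
$$\Def(A)/\!/\Aut(A)\cong(\oM,[X])$$
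which sends each smooth hypersurface in the miniversal family to its class in $\cM_{n,d}$.
\end{enumerate}
\end{theorem}

Thus $\oM$ is a moduli space in the same analytic sense as the compactifications of \cite{OSS}. One consequence is a stable reduction theorem with $k$-rational limits:

\begin{corollary}\label{reduction}
Let $d,k,n$ be as above. After a finite base change, every algebraic family of smooth $n$-dimensional hypersurfaces of degree $d$ over a punctured curve extends, near the puncture, to a flat family of weighted complete intersections with balanced special fiber. This fiber is $k$-rational, and it is unique up to isomorphism.
\end{corollary}

\begin{remark}
(1) The degeneration to keep in mind is $\{FG+tH=0\}$. Adjoining the variable $y=F/t$ replaces the reducible limit by $\{F=yG+H=0\}$. For $F=G$ this is the construction of Mori \cite{Mori}, which is central to the work of Shah \cite{Shah} and Laza--O'Grady \cite{LO} on $K3$ surfaces. In general it produces orbifold points, and this is the reason for working with stacks.

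\smallskip\noindent
(2) It is easy to find some $k$-rational limit when $n$ is large, for instance a cone over a Fermat hypersurface. The content of Theorem~\ref{main} is that the limits can be chosen so as to form a separated moduli space.

\smallskip\noindent
(3) The constant $c_d$ is effective but large. In particular, we do not reach the value $k=(n+2)/d-1$ which occurs in Park's conjecture on period maps \cite{Park}.
\end{remark}

We construct $\oM$ from a space $\cW$ of graded algebra structures, acted on by a product of general linear groups. GIT quotients of such spaces were studied by Behrend and Noohi \cite{BN}. Their setting does not confine the limits to complete intersections, so we take instead a K\"ahler quotient of $\cW$, in the spirit of Kempf and Ness \cite{KN}. We do not know that the relevant $(1,1)$-form is positive on all of $\cW$. The main estimate is that it is positive wherever the moment map vanishes, and Morse theory then takes the place of global convexity. The estimate rests on the principle, familiar from the fourth moment theorem \cite{NP}, that forms with small contractions behave like independent variables.

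The paper is organized as follows. Section~\ref{s2} gives a criterion for $k$-rationality in terms of a weighted version of the strength of Ananyan and Hochster \cite{AH}. In Section~\ref{s3} we define balanced algebras and show that they form a compact set. Section~\ref{s4} contains the curvature estimate. Theorem~\ref{main} and Corollary~\ref{reduction} are proved in Section~\ref{s5}.

\subsection*{Notations and Conventions}
We work over $\C$. Put $N=n+2$ and $S=\C[x_1,\dots,x_N]$. The letter $C$ denotes constants depending only on $d$, and $c$ is an integer which is sufficiently large in terms of $d$. Define
$$\lambda_d=1,\qquad \Lambda_j=(k+2)\lambda_j\quad(2\le j\le d),\qquad \lambda_{j-1}=\Lambda_j^{c+1}\quad (3\le j\le d).$$
We assume that $N/d\ge \Lambda_2^{c+1}$. This holds if $n\ge (k+2)^{c_d}$ for a suitable $c_d$. The \textsl{weights} are $w_1=1$ and $w_j=N/(d\lambda_j)$ for $2\le j\le d$. With $\varepsilon=2^{-c}$, they satisfy
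\begin{equation}\label{weights}
w_j\ge \Lambda_j^c\,w_{j-1},\qquad w_{j-1}w_d\le \varepsilon w_j^2\qquad (2\le j\le d).
\end{equation}

\section{Some results on forms of high strength}\label{s2}

Call a system of forms in a positively graded polynomial ring \textsl{normal} (resp.\ \textsl{$k$-rational}) if it is a regular sequence defining a normal (resp.\ $k$-rational) cone.

\begin{lemma}\label{perm}
Each of these two properties is Zariski open in the coefficients, and passes to unions of systems in disjoint sets of variables. If $\psi$ is a graded homomorphism of polynomial rings and $\psi(q)$ has the property, then so does $q$.
\end{lemma}
\begin{proof}
Both properties can be tested at the vertex. An lci subvariety of codimension $r$ in a smooth variety is $k$-rational if and only if its minimal exponent is greater than $k+r$ \cite{CDM}. By \cite[Theorem 1.2]{CDMO}, the minimal exponent is lower semicontinuous in families, and it does not increase on restriction to a smooth hypersurface containing no component. This gives openness for $k$-rationality. Products are handled by the K\"unneth formula for $\Omega^\bullet$ and $\underline\Omega^\bullet$. The corresponding facts for normality are standard.

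For the last statement, $V(\psi(q))\subseteq\mathbb{A}^b$ is cut out of $V(q)\times\mathbb{A}^b$ by the equations of the graph of $\psi$. By dimension, these equations and $q$ form a regular sequence. The property therefore lifts one equation at a time.
\end{proof}

Define the \textsl{weight} of a list of forms $F_1,\dots,F_r$ to be $\sum w_{\deg F_l}$.

\begin{proposition}\label{criterion}
Let $U$ be a positively graded polynomial ring. For $2\le i\le d$, let $q_i$ be a tuple of $m_i\le C\lambda_i$ forms of degree $i$. Suppose that, for every $i$:
\begin{itemize}
\item[$(*)$] no nontrivial linear combination of $q_i$ lies in an ideal generated by $q_2,\dots,q_{i-1}$ and a list of forms of degrees in $[1,i-1]$ whose weight is less than $w_i/2$.
\end{itemize}
Then the system $(q_2,\dots,q_d)$ is $k$-rational.
\end{proposition}

The equations of low degree may be too numerous for \cite{AH} to apply, so we need a relative argument. The following lemma is a relative form of the universality theorem of Kazhdan and Ziegler \cite{KZ}; compare also \cite{LZ}. The second half of its proof adapts an argument of Bik, Draisma and Eggermont \cite{BDE}.

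Given an integer $e\ge1$, let $Z_l$ be a set of $m_l\Lambda_l^e$ variables of degree one, and let $V_l$ be the space of $m_l$-tuples of forms of degree $l$ in $Z_l$. Let $\cH_i(e)$ be the scheme of graded homomorphisms $\psi\colon U\to\C[Z_2,\dots,Z_i]$ such that, for each $l<i$, the tuple
$$\pi_l(\psi)=\psi(q_l)|_{Z_2=\dots=Z_{l-1}=0}$$
involves only the variables $Z_l$. The same formula defines $\pi_i$, so we have maps $\pi_l\colon\cH_i(e)\to V_l$ for $l\le i$.

\begin{lemma}\label{universal}
Assume the hypotheses of Proposition~\ref{criterion}. If $c$ is large in terms of $d$ and $e$, then $\cH_i(e)$ is integral and each $\pi_l$ is dominant.
\end{lemma}

We first record how the lemma is used. Given dense open subsets of $V_2,\dots,V_i$, it provides a $\psi$ such that each $\pi_l(\psi)$ lies in the given subset. Multiply $Z_l$ by $t^{\gamma_l}$, where $\gamma_{l-1}>d\gamma_l>0$, divide $\psi(q_l)$ by $t^{l\gamma_l}$, and let $t\to0$. Then
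\begin{equation}\label{degen}
(\psi(q_2),\dots,\psi(q_i))\ \text{ degenerates to }\ (\pi_2(\psi),\dots,\pi_i(\psi)),
\end{equation}
which is a union of general systems in disjoint sets of variables.

\begin{proof}[Proof of Lemma~\ref{universal}]
We use induction on $i$, for all $e$ at once. The scheme $\cH_2(e)$ is an affine space. For $i>2$, the definition of $\cH_i(e)$ makes sense with $q=(q_2,\dots,q_{i-1})$ replaced by any system $q'$ of the same degrees. Write $\cH(q')$ for the resulting system of equations. Choose $e'=e'(d,e)$ so that each form of degree $l$ contributes $s\le B/2-1$ equations, where $B=\Lambda_l^{e'}$.

For a Fermat form of degree $l$ in $B$ variables, these equations are, up to scalars, $\sum_{b=1}^B\mu(v_b)=0$. Here $\mu$ runs over $s$ distinct monomials and the $v_b$ are disjoint sets of variables. A nontrivial combination of them has a critical locus of codimension at least $B$. So the Jacobian matrix drops rank in codimension at least $B-s+1\ge s+3$, and the equations form a normal system. By Lemma~\ref{perm}, $\cH(q')$ is normal when $q'$ is a general $m_l$-tuple of degree $l$ in $m_lB$ variables. Now apply \eqref{degen} with $(i-1,e')$ in place of $(i,e)$. By Lemma~\ref{perm} again, $\cH(q)$ is normal. Hence the cone $\cH_i(e)$ is integral.

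The maps $\pi_l$ with $l<i$ are dominant by induction, since $\cH_{i-1}(e)\subseteq\cH_i(e)$. Let $H$ be the scheme of graded homomorphisms $U\to\C[Z_i]$ killing $q_2,\dots,q_{i-1}$. It is a retract of $\cH_i(e)$, hence reduced. Suppose that $\pi_i(H)$ is not dense, and let $Q$ be a nonzero polynomial of least degree vanishing on it. Choose $\psi\in H$ such that $dQ\neq0$ at $\pi_i(\psi)$.

For a linear form $\ell$ in $Z_i$, substitute $\psi(u)+\ell^{\deg u}u$ for each variable $u$ of $U$. A form $p$ of degree $l$ becomes
$$\psi(p)+\ell^lp+\sum_{0<a<l}\ell^ap^{(a)},\qquad p^{(a)}\in U_a\otimes\C[Z_i]_{l-a},$$
where $p^{(a)}$ does not depend on $\ell$. Let $\mathfrak a\subseteq U$ be generated by the coefficients of the $p^{(a)}$, for $p$ among $q_2,\dots,q_i$. By \eqref{weights}, these generators have weight at most
$$\sum_{l\le i}d\,m_l\,(m_i\Lambda_i^e)^d\,w_{l-1}<w_i/2$$
if $c$ is large. The substitution is a point of $H$ with values in $U/(q_2,\dots,q_{i-1},\mathfrak a)$. As $H$ is reduced, $Q(\pi_i(\psi)+\ell^iq_i)=0$ in this graded ring. The component of degree $i$ of this identity is $dQ(\ell^iq_i)=0$. Since the powers $\ell^i$ span all forms of degree $i$, this is a nontrivial linear relation among the entries of $q_i$ for some $\ell$. That contradicts $(*)$.
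\end{proof}

\begin{proof}[Proof of Proposition~\ref{criterion}]
Choose $e=e(d)$ with $(k+2)^e>d(k+1)$. A Fermat form of degree $l$ in $\Lambda_l^e$ variables has minimal exponent $\Lambda_l^e/l>k+1$. So the general element of $V_l$ is $k$-rational. Apply \eqref{degen} with $i=d$ and Lemma~\ref{perm}.
\end{proof}

\section{Balanced algebras}\label{s3}

\subsection{The parameter space}
For $1\le j<d$, fix a vector space $R_j$ of dimension $\dim S_j$. Let
$$P=\Sym(R_1\oplus\dots\oplus R_{d-1}),\qquad G=\prod\GL(R_j),$$
where $R_j$ has degree $j$. Let $P_j^+\subseteq P_j$ be spanned by the products of at least two generators.

We choose data in increasing degree $j=2,\dots,d$, starting from $I_1=0$. Given $I_i\subseteq P_i$ for $i<j$, put
$$J_j=\sum_{i<j}I_iP_{j-i},\qquad E_j=P_j^+/J_j .$$
If $j<d$, choose a linear map $\phi_j\colon E_j\to R_j$ and put $I_j=\{p-\phi_j(p):p\in P_j^+\}$. If $j=d$, choose $f\in E_d$. Let $\cW$ be the set of $z=(\phi_2,\dots,\phi_{d-1},f)$ such that $\dim E_j=\dim S_j$ for all $j$.

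When $\phi_2,\dots,\phi_{j-1}$ are invertible, $E_j=\Sym^jR_1$. So the dimension condition is open and dense at each step, and $\cW$ is obtained by repeatedly passing to an open subset and to the total space of a vector bundle. In particular, $\cW$ is a smooth irreducible $G$-variety.

Attach to $z$ the graded algebra $A_z=P/(I_2,\dots,I_{d-1},f)$. For $2\le j<d$, its minimal generators and minimal relations of degree $j$ are given by the cokernel and the kernel of $\phi_j$. These have the same dimension $m_j$. Two points with $f\ne0$ have isomorphic algebras exactly when they lie in the same $G$-orbit, because the grading torus rescales $f$. Let $\cW^\circ$ be the open set where all $\phi_j$ are invertible and $f$ defines a smooth hypersurface. Then $\cW^\circ/G=\cM_{n,d}$.

\subsection{The metric}
Choose Hermitian metrics on the $R_j$, and let $K\subseteq G$ be the unitary subgroup. Give $P$ the Fock metric: in orthonormal generators, the monomials $\mu=y^a/\sqrt{a!}$ form an orthonormal basis. For $p\in P$, let $p^\dagger$ be the adjoint of multiplication by $p$. It is a differential operator with constant coefficients. We write $\partial_\mu p$ for the polynomial $\mu^\dagger(p)$. The Leibniz rule gives the identity of operators
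\begin{equation}\label{wick}
p^\dagger q=\sum_\mu(\partial_\mu q)(\partial_\mu p)^\dagger .
\end{equation}
In degrees at most $d$, the multiplication map $P_a\otimes P_b\to P_{a+b}$ has norm at most $2^{d/2}$. This has two consequences in those degrees:
\begin{enumerate}
\item[(F1)] If $p_\iota\in P_a$ satisfy $\sum|\la p,p_\iota\ra|^2\le B|p|^2$ for all $p\in P_a$, then $\sum|p_\iota^\dagger v|^2\le CB|v|^2$.
\item[(F2)] The operator $\sum q_\iota p_\iota^\dagger$ has norm at most $C|\sum q_\iota\otimes\bar p_\iota|$.
\end{enumerate}
We give $E_j$ the quotient metric, and identify it with the orthogonal complement of $J_j$ in $P_j^+$. Thus
\begin{equation}\label{harmonic}
p^\dagger\xi=0\qquad\text{for }\xi\in E_j,\ p\in I_i,\ i<j .
\end{equation}

For $2\le j<d$, choose orthonormal bases $e_\beta$ of $E_j$ and $y_\beta$ of $R_j$ with $\phi_je_\beta=\sqrt{u_\beta}\,y_\beta$ and $u_\beta\ge0$. The indices $\alpha,\beta$ will run over all these bases, and $|\beta|=j$ denotes the degree. Put $\nu_\beta=(1+u_\beta)^{-1}$ and
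$$r_\beta=\sqrt{\nu_\beta}\,e_\beta-\sqrt{1-\nu_\beta}\,y_\beta,\qquad h_\beta=\sqrt{1-\nu_\beta}\,e_\beta+\sqrt{\nu_\beta}\,y_\beta .$$
The $r_\beta$ of degree $j$ are an orthonormal basis of $I_j\cap J_j^\perp$, and the $h_\beta$ are an orthonormal basis of $I_j^\perp$.

Fix a rational number $\eta>0$ with $\sqrt\eta\,w_d\dim S_d\le1$. Put $a_1=1$, $a_d=w_d$, and $a_j=(1-\eta)w_j$ otherwise. Consider the $G$-linearized $\mathbb{Q}$-line bundle
$$L=\det R_1\otimes\bigotimes_{j=2}^{d-1}(\det R_j\otimes\det E_j^{-1})^{a_j}$$
on $\cW$. Multiply its natural metric $|\cdot|^2$ by $e^{-\Psi}$, where
$$\Psi=|f|^2+\sum_\beta w_{|\beta|}\bigl(\log(1+u_\beta)-\nu_\beta\bigr).$$
This gives a smooth $K$-invariant metric $\|\cdot\|^2$.

\begin{definition}
Let $z\in\cW$ and $0\neq l\in L_z$. Regard $\Phi_z=-\log\|l\|^2$ as a function of the Hermitian metrics on the $R_j$, that is, as a function on $G/K$. Then $z$ is \textsl{balanced} if the given metrics are a critical point of $\Phi_z$. We use the same word for $A_z$ and for the associated stack. The set of balanced points is denoted by $\cB$. It is the zero set of the moment map of $(L,\|\cdot\|)$.
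\end{definition}

\subsection{The balancing equations}
Put $\omega_\beta=w_{|\beta|}(\nu_\beta^2-\eta)$. If these numbers are nonnegative, let $\Xi$ be the list consisting of $f$ and all the $\sqrt{\omega_\beta}\,e_\beta$. For $p\in P_i$ with $1\le i<d$, put
$$D(p)=\sum_{\xi\in\Xi,\ \deg\xi>i}|p^\dagger\xi|^2 .$$

\begin{lemma}\label{balanced}
Let $z$ be balanced. Then $\omega_\beta\ge0$, that is, $\nu_\beta\ge\sqrt\eta$. Moreover:
\begin{enumerate}
\item[\rm(i)] $D(p)=|p|^2$ for $p\in P_1$, and $D(p)=\sum_{|\beta|=i}(\omega_\beta/\nu_\beta)|\la p,h_\beta\ra|^2$ for $p\in P_i$, $i\ge2$. In particular, $D(p)\le w_i|p|^2$.
\item[\rm(ii)] $|f|^2=w_d$, $\sum_\Xi|\xi|^2\le Cw_d$, and $m_i\le C\lambda_i$.
\item[\rm(iii)] $\sum_{|\beta|=i}|p^\dagger r_\beta|^2\le C(w_a/w_i)|p|^2$ for $p\in P_a$ and $0<a<i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Vary the metric of $E_j$, $j<d$, to first order by a Hermitian operator $B$. Then $\Phi_z$ changes by $\sum\omega_\beta\la Be_\beta,e_\beta\ra$. Similarly, a variation $B$ on $R_i$ contributes directly $-\sum\omega_\beta\la By_\beta,y_\beta\ra$ if $i\geq2$, and $-\operatorname{tr}B$ if $i=1$. The variation $B=\la\cdot,y\ra y$ on $R_i$ changes the square norm of $\xi\in E_j$ by $|y^\dagger\xi|^2$, which is zero unless $j>i$. Descending induction on $i$ now shows that $\omega_\beta\ge0$ and that
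$$D(y)=\sum_{|\beta|=i}\omega_\beta|\la y,y_\beta\ra|^2\quad(y\in R_i,\ i\ge2),\qquad D(y)=|y|^2\quad(y\in R_1).$$
By \eqref{harmonic}, $D(p)$ only depends on $p$ modulo $I_i$, and $y_\beta\equiv\sqrt{\nu_\beta}\,h_\beta$. This proves (i).

Put $t_1=N$, $t_d=|f|^2$, and $t_i=\sum_{|\beta|=i}\omega_\beta$ otherwise. Summing $D(y)$ over an orthonormal basis of $R_i$ gives $t_i\le d\sum_{j>i}t_j$. Euler's identity gives $\sum_{i<d}it_i=\sum_{j>1}jt_j$, so $t_d=N/d=w_d$. Hence $t_i\le Cw_d$. Also $a_im_i\le t_i$, since $\omega_\beta=a_i$ when $u_\beta=0$. This proves (ii).

For (iii), note that $p^\dagger r_\beta=\sqrt{\nu_\beta}\,p^\dagger e_\beta$, and that
$$w_i\nu_\beta\le\omega_\beta+(1-\nu_\beta)\frac{\omega_\beta}{\nu_\beta}+w_i\sqrt\eta .$$
Multiply by $|p^\dagger e_\beta|^2$ and sum over $|\beta|=i$. The first term contributes at most $D(p)$. By (i), the second contributes $\sum_{\deg\mu=i-a}D(p\mu)$, which is at most $CD(p)$ by (F1). The third contributes at most $C|p|^2$, by the choice of $\eta$.
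\end{proof}

\subsection{Compactness}
Let $z$ be balanced, and fix a degree $m\le d$. On tuples $v=(v_\beta)_{|\beta|<m}$ with $v_\beta\in P_{m-|\beta|}$, define
$$\sM v=\sum_\beta r_\beta v_\beta,\qquad (\sT v)_\alpha=\sum_\beta\ \sum_{0<\deg\mu<\min(|\alpha|,|\beta|)}(\partial_\mu r_\beta)(\partial_\mu r_\alpha)^\dagger v_\beta .$$
The image of $\sM$ is $J_m$, and $(\sM^*\zeta)_\beta=r_\beta^\dagger\zeta$. Expand $r_\alpha^\dagger r_\beta$ by \eqref{wick}. The terms with $\deg\mu=\min(|\alpha|,|\beta|)$ add up to $\delta_{\alpha\beta}$, because the $r_\beta$ of degree $j$ are orthonormal and orthogonal to $J_j$. Therefore
\begin{equation}\label{gram}
(\sM^*\sM v)_\alpha=v_\alpha+(\sT v)_\alpha+\sum_\beta r_\beta r_\alpha^\dagger v_\beta .
\end{equation}

\begin{lemma}\label{gap}
If $z$ is balanced, then $|\zeta|^2\le2|\sM^*\zeta|^2$ for all $\zeta\in J_m$.
\end{lemma}
\begin{proof}
We have $\la\sT v,v'\ra=\sum\la(\partial_\mu r_\alpha)^\dagger v_\beta,(\partial_\mu r_\beta)^\dagger v'_\alpha\ra$. By Lemma~\ref{balanced}(iii), the forms $\partial_\mu r_\alpha$ with $|\alpha|=i$ and $\deg\mu=a$ satisfy the hypothesis of (F1) with $B=Cw_{i-a}/w_i\le C\varepsilon$. By the Cauchy--Schwarz inequality, $\sT$ has norm at most $C\varepsilon\le1/2$.

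Take $v=\sM^*\zeta$ and pair \eqref{gram} with $v$. The last term contributes $\sum|r_\alpha^\dagger r_\beta^\dagger\zeta|^2\ge0$. Hence $|\sM\sM^*\zeta|^2\ge\frac12|\sM^*\zeta|^2$. So the nonzero eigenvalues of $\sM\sM^*$ are at least $1/2$.
\end{proof}

\begin{corollary}\label{compact}
The set $\cB$ is compact.
\end{corollary}
\begin{proof}
Given a sequence in $\cB$, we may assume that the vectors $e_\beta,y_\beta,f\in P$ and the numbers $\nu_\beta\in[\sqrt\eta,1]$ converge. By Lemma~\ref{gap}, the rank of $\sM$ does not drop in the limit, in any degree $m\le d$. So the limit is a point of $\cW$, and it is balanced by continuity.
\end{proof}

The following is the main estimate of the paper.

\begin{theorem}\label{positive}
The curvature form of $(L,\|\cdot\|)$ is positive definite at every balanced point.
\end{theorem}

\section{Proof of Theorem~\ref{positive}}\label{s4}

\subsection{The curvature formula}
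Let $z(t)$ be a holomorphic curve through $z$. Let $\sigma\colon J_m\to E_m$ be the derivative of the family of subspaces $J_m(t)\subseteq P_m^+$. Trivialize the bundle $E_m(t)$ by the constant vectors of $E_m=E_m(0)$. In this frame the metric is $1-|t|^2\sigma\sigma^*+O(|t|^3)$. Let $\dot\phi_j$ and $\dot f$ be the derivatives in these frames. They determine the tangent vector.

The vector $r_\beta$ extends to the section $\sqrt{\nu_\beta}(e_\beta-\phi_j(t)e_\beta)$ of $I_j(t)$. Let $\theta_\beta\in I_j^\perp$ be the projection of its derivative, and put
$$\theta_{\alpha\beta}=\la\theta_\beta,h_\alpha\ra=-\sqrt{\nu_\alpha\nu_\beta}\,\la\dot\phi_je_\beta,y_\alpha\ra,\qquad Q_j=\sum_{|\beta|=j}\nu_\beta|\theta_\beta|^2,\qquad Q=\sum_jw_jQ_j .$$
Then $Q=0$ only if all $\dot\phi_j$ vanish.

Where the $\phi_j$ are invertible, we can trivialize $L$ by their determinants and a fixed vector of $\det R_1$. The potential of the metric is then, up to a constant,
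\begin{equation}\label{potential}
|f|^2+\sum_j\operatorname{tr}g_j(\phi_j^*\phi_j),\qquad g_j(u)=w_j\Bigl(\log(1+u)-\frac1{1+u}\Bigr)-a_j\log u .
\end{equation}
Note that $u_\beta g_j'(u_\beta)=-\omega_\beta$. For flat metrics, the Levi form of $\operatorname{tr}g_j(\phi^*\phi)$ is diagonal in the entries $\la\dot\phi e_\beta,y_\alpha\ra$. Its coefficients are the divided differences of $ug_j'(u)$, namely
$$\frac{\omega_\beta-\omega_\alpha}{u_\alpha-u_\beta}=w_j\nu_\alpha\nu_\beta(\nu_\alpha+\nu_\beta).$$
The variation of the metrics on the $E_m$ adds $-|\sigma^*f|^2-\sum\omega_\beta|\sigma^*e_\beta|^2$. The resulting formula holds on all of $\cW$ by continuity. At a balanced point, the curvature on our tangent vector is therefore
\begin{equation}\label{levi}
|\dot f|^2+\sum_{|\alpha|=|\beta|}w_{|\beta|}(\nu_\alpha+\nu_\beta)|\theta_{\alpha\beta}|^2-\sum_{\xi\in\Xi}|\sigma^*\xi|^2 .
\end{equation}

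\subsection{The main term}
Fix $\xi\in\Xi$ of degree $m$. Put $\zeta=\sigma^*\xi\in J_m$, and define $b=b(\xi)$ by $b_\beta=\theta_\beta^\dagger\xi$. Differentiating the products $r_\beta v$ shows that $\sM^*\zeta=b$. By \eqref{harmonic}, $r_\alpha^\dagger b_\beta=0$, so \eqref{gram} gives $\sM^*\sM b=b+\sT b$. Hence
$$\la\zeta,\sM b\ra=|b|^2,\qquad|\sM b|^2=|b|^2+\la\sT b,b\ra,\qquad\sM^*(\zeta-\sM b)=-\sT b .$$
By Lemma~\ref{gap},
$$|\zeta|^2=|b|^2-\la\sT b,b\ra+|\zeta-\sM b|^2\le|b|^2+|\la\sT b,b\ra|+2|\sT b|^2 .$$
By Lemma~\ref{balanced}(i),
$$\sum_\xi|b(\xi)|^2=\sum_\beta D(\theta_\beta)\le\sum_{|\alpha|=|\beta|}w_{|\beta|}\nu_\alpha|\theta_{\alpha\beta}|^2 .$$
This cancels the terms with $\nu_\alpha$ in \eqref{levi}. So \eqref{levi} is at least
\begin{equation}\label{lower}
|\dot f|^2+Q-\sum_\xi\bigl(|\la\sT b,b\ra|+2|\sT b|^2\bigr).
\end{equation}

\subsection{The error terms}
We show that the sum in \eqref{lower} is at most $C\varepsilon Q$. It suffices to treat the part $\sT'$ of $\sT$ in which $|\alpha|=i$, $|\beta|=j$ and $\deg\mu=a$ are fixed, with $0<a<\min(i,j)$. Put
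$$\Theta^j_\mu=\sum_{|\beta|=j}\partial_\mu r_\beta\otimes\bar\theta_\beta=(\partial_\mu\otimes1)\sum_{|\beta|=j}\sqrt{\nu_\beta}\,e_\beta\otimes\bar\theta_\beta .$$
By (F1), $\sum_\mu|\Theta^j_\mu|^2\le CQ_j$.

First, $(\sT'b)_\alpha=\sum_{\mu,\beta}(\partial_\mu r_\beta)(\theta_\beta\,\partial_\mu r_\alpha)^\dagger\xi$. By (F2),
$$|\sT'b|^2\le C|\xi|^2\sum_\alpha\Bigl|\sum_\mu\Theta^j_\mu\otimes\overline{\partial_\mu r_\alpha}\Bigr|^2\le C|\xi|^2\,\frac{w_a}{w_i}\,Q_j .$$
For the second inequality, expand the $\Theta^j_\mu$ in an orthonormal basis. If $c_\mu$ is the coefficient of $\Theta_\mu^j$ on one basis vector, apply Lemma~\ref{balanced}(iii) to $p=\sum c_\mu\mu$. Now $\sum|\xi|^2\le Cw_d$, and $w_aw_d\le\varepsilon w_iw_j$ by \eqref{weights}. Hence
$$\sum_\xi|\sT'b|^2\le C\varepsilon w_jQ_j .$$

Second, for each $\mu$ write $\Theta^j_\mu=\sum_\iota q_\iota\otimes\bar p_\iota$ and $\Theta^i_\mu=\sum_\kappa q'_\kappa\otimes\bar p'_\kappa$, where $(p_\iota)$ and $(p'_\kappa)$ are orthonormal families. The contribution of $\mu$ to $\la\sT'b,b\ra$ is
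$$\sum_{\alpha,\beta}\la(\partial_\mu r_\alpha)^\dagger\theta_\beta^\dagger\xi,\,(\partial_\mu r_\beta)^\dagger\theta_\alpha^\dagger\xi\ra=\sum_{\iota,\kappa}\la p_\iota^\dagger(q'_\kappa)^\dagger\xi,\,(p'_\kappa)^\dagger q_\iota^\dagger\xi\ra .$$
By the Cauchy--Schwarz inequality and (F1), its absolute value is at most
$$C\Bigl(\sum_\kappa|(q'_\kappa)^\dagger\xi|^2\Bigr)^{1/2}\Bigl(\sum_\iota|q_\iota^\dagger\xi|^2\Bigr)^{1/2}.$$
The forms $q'_\kappa$ and $q_\iota$ have degrees $i-a$ and $j-a$. Summing over $\xi$ by Lemma~\ref{balanced}(i), and then over $\mu$, we get
$$\sum_\xi|\la\sT'b,b\ra|\le C\sqrt{w_{i-a}w_{j-a}}\sum_\mu|\Theta^i_\mu||\Theta^j_\mu|\le C\varepsilon\sqrt{w_iQ_i\,w_jQ_j}.$$

Thus \eqref{lower} is at least $|\dot f|^2+(1-C\varepsilon)Q$. For $c$ large, this is positive on every nonzero tangent vector. \qed

\section{Proof of Theorem~\ref{main} and Corollary~\ref{reduction}}\label{s5}

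\subsection{Smooth hypersurfaces are balanced}
In the next lemma, the constant $C'$ may depend on $N$.

\begin{lemma}\label{disc}
For some $m>0$ there is a $G$-invariant section $s$ of $L^m$, vanishing exactly on $\cW-\cW^\circ$, such that
\begin{equation}\label{sbound}
\|s\|^{2/m}\le C'\,|f|^{2w_d}e^{-|f|^2}\prod_\beta u_\beta^{a_{|\beta|}-1}(1+u_\beta)^{1-w_{|\beta|}} .
\end{equation}
\end{lemma}
\begin{proof}
Adjoin to $P$ a variable $y'_\beta$ of degree $d-|\beta|$ for each $\beta$. Let $F$ be a form of degree $d$ in the enlarged ring. Replace each variable of degree $j$ by the $j$-th power of a new variable in the partial derivatives of $F$, and let $\Res(F)$ be the resultant of the forms so obtained. It vanishes exactly when $F$ has a critical point other than the origin. This locus is preserved by the connected group of graded automorphisms, so $\Res$ is a semi-invariant.

Let $E$ be the product of the degrees of the partial derivatives. Scaling one variable of degree $j$ multiplies $\Res$ by the power $E/j+E/(d-j)$ of the scalar. Hence a suitable positive power $\Delta$ of $|\Res|$ satisfies
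$$\Delta(F\circ\gamma)=\Delta(F)\prod_j|\det\gamma_j|^{2b_j},\qquad b_j=\frac{d-1}{j(d-j)}\le b_1=1,$$
where $\gamma_j$ is the linear part in degree $j$ of a graded automorphism $\gamma$.

Suppose that the $\phi_j$ are invertible. Take orthonormal coordinates $x$ on $R_1$, and write $f=f_0(x)+\sum v_\beta r_\beta$ in $P_d$. The form $F=f+\sum y'_\beta r_\beta$ is obtained from $F_0=f_0+\sum y'_\beta y_\beta$ by the substitution $y_\beta\mapsto r_\beta$, $y'_\beta\mapsto y'_\beta+v_\beta$. So $\Delta(F)\ge\Delta(F_0)\prod(1-\nu_\beta)$. If $|f|=1$, the coefficients of $F$ are bounded. Moreover, $\Delta(F_0)$ is a constant times a power of the absolute value of the discriminant of $f_0$, and is homogeneous of degree $2N/d$ in $f_0$. Therefore
$$\Delta(F_0)\le C'|f|^{2w_d}\prod(1-\nu_\beta)^{-1}.$$

A power of the discriminant is an invariant section of $(\det R_1)^m$. Let $s$ be its product with $\prod(\det\phi_j)^{ma_j}$. The last inequality and \eqref{potential} give \eqref{sbound}. As $a_j>1$ for $2\le j<d$, the section extends by zero to the locus where some $\phi_j$ is not invertible.
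\end{proof}

\begin{proposition}\label{unique}
For $z\in\cW^\circ$, the function $\Phi_z$ has exactly one critical point, and this point is its global minimum. Thus each $G$-orbit in $\cW^\circ$ meets $\cB$ in exactly one $K$-orbit.
\end{proposition}
\begin{proof}
Up to a constant, $\Phi_z=-\log\|s(z)\|^{2/m}$. We have $1<a_j<w_j$ for $2\le j<d$. So \eqref{sbound} shows that $\Phi_z$ is bounded below, and that $|f|^{\pm1}$ and all $u_\beta^{\pm1}$ are bounded on each sublevel set. It follows that the metric on $\det R_1$ is bounded above and below there. By induction on $j$, the metrics on $E_j$ and $R_j$ are uniformly comparable to the metric of $\Sym^jR_1$. So $f$ has bounded norm in $\Sym^dR_1$. A smooth form of degree $d\ge3$ is stable \cite{MFK}, so the metric on $R_1$ stays in a compact set. Thus $\Phi_z$ is proper.

The second derivative of $\Phi_z$ along a geodesic of $G/K$ is a positive multiple of the curvature form on the corresponding tangent vector to the orbit. The stabilizer of $z$ is finite. So, by Theorem~\ref{positive}, every critical point is a nondegenerate local minimum. By Morse theory, a proper function which is bounded below on a connected manifold and has only such critical points has exactly one.
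\end{proof}

\subsection{The moduli space}
Put $\oM=\cB/K$. By Theorem~\ref{positive}, the curvature form is K\"ahler on a $K$-invariant neighborhood of $\cB$. We apply the K\"ahler reduction theorem \cite{HHL}, in the form of \cite[Theorems 1--3 and Corollary 4]{HS}, which does not require $G$ to act on this neighborhood. It states the following.
\begin{itemize}
\item $\oM$ is a normal complex space.
\item Each $z\in\cB$ has a $K$-invariant neighborhood in $\cW$ with a holomorphic map $p$ to $\oM$ extending the quotient map. This map identifies holomorphic functions on $\oM$ with $K$-invariant holomorphic functions.
\item Invariant local potentials for the form and the moment map induce continuous strictly plurisubharmonic functions on $\oM$.
\end{itemize}

\begin{proposition}\label{moduli}
The space $\oM$ is projective and contains $\cM_{n,d}$ as a dense Zariski open subset. Distinct points of $\oM$ have nonisomorphic algebras. For $z\in\cB$, the stabilizer $G_z$ is reductive, and the germ of $\oM$ at $z$ is that of $T_z/\!/G_z$ at the origin, where $T_z$ is the normal space to the orbit.
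\end{proposition}
\begin{proof}
The space $\oM$ is compact by Corollary~\ref{compact}. Since the moment map vanishes on $\cB$, the identity component of $K_z$ acts trivially on $L_z$ for $z\in\cB$. So a sufficiently divisible power of $L$ has an invariant holomorphic frame near each $K$-orbit in $\cB$. It descends to a line bundle on $\oM$ with a continuous metric whose potentials are strictly plurisubharmonic. By Richberg's smoothing theorem \cite{Ri} and Grauert's criterion \cite{Gr}, this bundle is ample.

The section $s$ descends as well, after taking a power. It does not vanish on any open subset of $\cW$, so $\{s\ne0\}$ is dense in $\oM$. The natural holomorphic map $\{s\ne0\}\to\cM_{n,d}$ is bijective by Proposition~\ref{unique}, hence an isomorphism by normality. It is algebraic, because a regular function on $\cM_{n,d}$ becomes a section of a power of $L$ after multiplication by a power of $s$.

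On $\cW^\circ$, each local map $p$ is therefore the classifying map to $\cM_{n,d}$. Suppose that $z$ and $gz$ are both balanced, with local maps $p$ and $p'$. Then $p'\circ g=p$ on a dense subset of a neighborhood of $z$, and hence on the whole neighborhood. So $z$ and $gz$ define the same point of $\oM$.

At a zero of the moment map of a K\"ahler form, the Lie algebra of $G_z$ is the complexification of that of $K_z$. So $G_z$ is reductive. The local ring of $\oM$ consists of the $K_z$-invariant germs at $z$ which are locally constant along $G$-orbits. By the previous paragraph, with $g\in G_z$, these germs are $G_z$-invariant. Restriction to a linearized slice identifies them with the invariant germs on $T_z$.
\end{proof}

\subsection{The singularities of balanced algebras}

\begin{proposition}\label{strength}
If $z$ is balanced, the minimal relations of $A_z$ satisfy condition $(*)$ of Proposition~\ref{criterion}.
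\end{proposition}
\begin{proof}
By Proposition~\ref{moduli}, $z$ is a limit of points of $\cB\cap\cW^\circ$. By Proposition~\ref{unique} and continuity, $\Phi_z$ attains its global minimum at the given metrics. In particular, it is bounded below.

Suppose that $(*)$ fails in degree $i$. Then there is a nonzero $q\in\ker\phi_i$, or $q=f$ if $i=d$, such that $q=\sum F_lG_l$ in $E_i$. Here we may take $F_l\in R_{j_l}$ and $G_l\in R_{i-j_l}$, and we have $\sum a_{j_l}<w_i/2\le a_i$.

For $t\ge1$ we define new metrics on the $R_j$, by induction on $j$. Express everything in terms of the original metrics. Let $\rho_j$ be the inverse of the Gram matrix of the new metric on $E_j$, which is determined by the lower degrees. Let the inverse Gram matrix on $R_j$ be
$$\kappa_j=1+\phi_j\rho_j\phi_j^*+t\sum_{j_l=j}F_lF_l^*,$$
where the middle term is omitted for $j=1$. The new metrics are bounded by the old ones. For them, $u_\beta\le1$ and $|F_l|^2\le1/t$, so $|q|^2=O(1/t)$. Hence
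$$\Phi_z=\log\det\kappa_1+\sum_{j=2}^{d-1}a_j\log\frac{\det\kappa_j}{\det\rho_j}+O(1).$$
Each $F_l$ multiplies $\det\kappa_{j_l}$ by $O(t)$. Without these terms, the ratio of determinants is
$$\frac{\det(1+\phi_j\rho_j\phi_j^*)}{\det\rho_j}=\det(\rho_j^{-1}+\phi_j^*\phi_j),$$
which is bounded. If $i<d$, it is $O(1/t)$ for $j=i$, because $\phi_iq=0$ and $|q|^2=O(1/t)$. If $i=d$, multiply the new square norm on each $R_j$ by $t^{j/d}$. This keeps $|f|$ bounded, does not change the $u_\beta$ or the ratios above, and lowers $\log\det\kappa_1$ by $a_d\log t$. In both cases,
$$\Phi_z\le\Bigl(\sum_la_{j_l}-a_i\Bigr)\log t+O(1),$$
which tends to $-\infty$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The variety $\oM$ and the description of its points are given by Proposition~\ref{moduli}. Let $z$ be balanced and $A=A_z$. By Lemma~\ref{balanced}(ii) and Proposition~\ref{strength}, Proposition~\ref{criterion} applies to a minimal presentation of $A$. So $A$ is a complete intersection and $\Spec A$ is $k$-rational. In particular, $A$ is the section ring of $(X,\mathcal{O}(1))$. The punctured cone is a $\mathbb{G}_m$-bundle over $X$, so $X$ is $k$-rational too. This proves (i). Part (ii) follows from the description of the minimal presentation in Section~\ref{s3} and the bound $m_j\le C\lambda_j$.

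As $A$ is a complete intersection, its flat graded deformations are obtained by deforming the equations. The equations of degree less than $d$ then define a flat family as well. So a graded deformation of $A$, with bases in degrees less than $d$ and a choice of the last equation, is the same as a deformation of $z$ in $\cW$. The choice of the last equation is absorbed by the grading torus. Hence a slice at $z$ is a miniversal deformation, and $\Def(A)=(T_z,0)$. The group $\Aut(A)$ is generated by $G_z$ and the grading torus, which is central and acts trivially on $\Def(A)$. Now (iii) follows from Proposition~\ref{moduli}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{reduction}]
The classifying map extends over the puncture, with value $[X]\in\oM$, say. By Theorem~\ref{main}(iii) and semistable replacement for affine quotients, it lifts after a finite base change to an arc through the origin of $\Def(A)$. Smooth hypersurfaces have finite automorphism groups. So, after a further base change, the induced family agrees with the given one away from the puncture.

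Conversely, a flat family with balanced special fiber $X'$ is induced from the miniversal deformation of its algebra. By Theorem~\ref{main}(iii), its classifying map tends to $[X']$. Since $\oM$ is separated, $X'\cong X$.
\end{proof}

\end{document}
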